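# Time–space lower bounds for unrestricted Boolean branching programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit Boolean function that requires time $T=\Omega(n\log(n/S))$ on every adaptive branching program with space $S$. The best previous bound, due to Ajtai and to Beame, Saks, Sun and Vee, was $\Omega\big(n\sqrt{\log(n/S)/\log\log(n/S)}\big)$. Our bound also holds for randomized programs and on average, with exponentially small advantage.

We also prove the first superlinear time bound for *nondeterministic* Boolean branching programs of subexponential size. In particular, semantic read-once nondeterministic programs for our function need size $2^{\Omega(n)}$, which settles a long-standing open problem.

## 1. Introduction

Raz and Zhan [RZ20] introduced the random-query model, in which a program receives random input bits instead of choosing them. They, Dinur [Din24], and Garg, Sundaresan and Velusamy [GSV26] proved nearly quadratic time–space tradeoffs in that model. A main motivation of this work is to make progress on decision problems in the standard model, where the program chooses what to read. We prove new bounds directly in the standard model.

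### Models

A *deterministic branching program* is an acyclic graph with a source. Each non-sink node queries an input bit and has one outgoing edge for each answer. Sinks are labelled $0$ or $1$. The program has *space* $S$ if it has at most $2^S$ nodes, and *time* $T$ if it makes at most $T$ queries on every input. The order and repetition of queries are unrestricted. A *randomized* program is a distribution over such programs.

A *nondeterministic* program is a directed graph with a source and a target, some of whose edges are labelled by literals. It accepts $y$ if all literals on some source–target path are true on $y$. It has space $S$ if it has at most $2^S$ nodes. It has time $T$ if every accepted input has such a path with at most $T$ labelled edges. It is *semantic read-once* if no consistent source–target path tests a variable twice, in which case $T\le n$.

### Previous results

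**Deterministic and randomized programs.** Ajtai [Ajt05] gave an explicit Boolean function for which linear time requires linear space. Beame, Saks, Sun and Vee [BSSV03] strengthened this to
$$T=\Omega\Big(n\sqrt{\log(n/S)/\log\log(n/S)}\Big)$$
and extended it to randomized programs with small error. To my knowledge this has remained the best bound for any explicit Boolean function. Bounds of order $n\log n$ or $n\log^2 n$ are known for variables over large domains [BJS01, BV02] and for *oblivious* programs, whose query sequence is fixed [BNS92].

**Nondeterministic programs.** Exponential size bounds are known when the number of reads is restricted on all paths, including inconsistent ones [BRS93]. Without that restriction, they are known for linear time over large domains [BJS01, Juk09] and for semantic read-once programs over a three-element domain [CEMP16]. Over $\{0,1\}$, even the semantic read-once case was open; see [Juk12, CEMP16].

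### New results

Logarithms are base 2. Section 2 defines polynomials $f_{n,r}:\{0,1\}^n\to\{0,1\}$ of degree at most four over $\mathbb F_2$. The combined function $\Phi_n(r,y)=f_{n,r}(y)$ has $n+\lceil\log n\rceil$ input bits and is computable in polynomial time.

There is an absolute constant $c>0$ such that, for all integers $2\le S\le cn$, the following two theorems hold with an explicit $r=\Theta(\log(n/S))$.

**Theorem 1.** Every deterministic or randomized branching program $B$ with space $S$ and time $T\le c\,n\log(n/S)$ satisfies, for uniform $y$,
$$\Pr[B(y)=f_{n,r}(y)]\le \tfrac12+2^{-S-1}.$$
Hence computing $\Phi_n$ with error $1/3$ in space $S$ requires time $\Omega(n\log(n/S))$.

**Theorem 2.** Every nondeterministic branching program that computes $f_{n,r}$, or $\Phi_n$, in space $S$ has time
$$T\ge c\,n\,(\log(n/S))^{1/260}.$$

Taking $S$ to be a small constant fraction of $n$ gives:

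**Corollary 3.** Nondeterministic programs computing $\Phi_n$ in time $O(n)$ have size $2^{\Omega(n)}$. This includes semantic read-once programs.

The exponent $1/260$ is not optimized. We do not obtain bounds of the form $n^{1+\varepsilon}$, and we do not improve the bound of [BNS92] for oblivious programs.

### The idea

Following [BRS93, BJS01], we cut a computation of length $tn$ into segments. We split the segments into two groups, each of which leaves a $2^{-O(t)}$ fraction of the input unread. The unread sets depend on the input. Fixing $m$ unread positions costs about $tm$ bits, while their Boolean values supply only $m$ bits. This is why large domains have been easier.

We use the randomness of the *positions* instead. Write the input as $x+D+E$, where $D$ and $E$ are random lists of positions to flip. The condition that the first group does not read $D$ is a conjunction of conditions, each involving $E$ and just one entry of $D$. The same holds for the second group with the roles exchanged. After halving both lists, the whole event is a four-party cylinder intersection, and a suitable quartic has very small discrepancy on such sets.

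For nondeterministic programs, flipping an unread bit can create new accepting paths, so the unread set is no longer stable. Section 5 overcomes this with an entropy argument.

## 2. The hard function

A random vector $u\in\mathbb F_2^k$ is *$\varepsilon$-biased* if $|\mathbb E(-1)^{\lambda(u)}|\le\varepsilon$ for every nonzero linear map $\lambda:\mathbb F_2^k\to\mathbb F_2$. A list is $\varepsilon$-biased if a uniformly random entry is.

Let $\mathbb F=\mathrm{GF}(2^\ell)$, with trace $\mathrm{Tr}:\mathbb F\to\mathbb F_2$. Let $v_1,\dots,v_n\in\mathbb F^4\cong\mathbb F_2^{4\ell}$ be a $2^{-r}$-biased list, where $r\ge1$. Define
$$My=\sum_i y_iv_i,\qquad h(z_1,z_2,z_3,z_4)=\mathrm{Tr}(z_1z_2z_3z_4),\qquad g(y)=h(My).$$
We call $g$ an *$(n,\ell,r)$-quartic*. The list spans $\mathbb F_2^{4\ell}$, so $n\ge4\ell$.

**Theorem 4.** Let $g$ be an $(n,\ell,r)$-quartic, and let $S$ be an integer with $1\le S\le \ell/2^r$.

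**(a)** If $r\ge1000$, every deterministic program $B$ with space $S$ and time at most $\lfloor r/1000\rfloor n$ satisfies $|\mathbb E_y(-1)^{g(y)+B(y)}|\le2^{-S}$.

**(b)** If a nondeterministic program computes $g$ with space $S$ and time $T$, then $r=O(\lceil T/n\rceil^{260})$.

To deduce Theorems 1 and 2, we use explicit small-bias sets [NN93]. There are polynomial-time constructions of size $O(k/\varepsilon^3)$ [ABNNR92, TaS17]. Thus, for an absolute integer $c_0$, a $2^{-r}$-biased list of at most $k2^{c_0r}$ vectors in $\mathbb F_2^k$ can be constructed in time $\mathrm{poly}(k,2^r)$.

Suppose $r\ge 1$ and $2^{(c_0+4)r}\le n$. Put
$$\ell=\lfloor n/2^{c_0r+2}\rfloor\ge n/2^{(c_0+3)r}.$$
The list for $k=4\ell$ has at most $n$ entries. Repeat it a whole number of times to obtain length $n'\in(n/2,n]$. Let $f_{n,r}$ be the resulting quartic on the first $n'$ variables. For all other $r$, set $f_{n,r}=0$. The field can be constructed deterministically in polynomial time [Sho90], so $\Phi_n$ is computable in polynomial time.

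Given $S$, take $r=\lfloor\log(n/S)/(c_0+4)\rfloor$. Then $S\le\ell/2^r$, and $r$ exceeds any desired constant when $c$ is small enough. Fixing variables increases neither time nor space. Theorems 1 and 2 now follow from Theorem 4, by fixing or averaging over the unused variables and the program's randomness.

From now on, $g$ and $S$ are as in Theorem 4.

## 3. The flip lemma

For a tuple $D$ of positions in $[n]$, write $y+D$ for $y$ with one flip applied for each entry of $D$. Write $D\subseteq U$ if all entries of $D$ lie in $U$.

**Lemma 5.** Let $\alpha_1,\alpha_2:\{0,1\}^n\to[-1,1]$ be arbitrary, and let $U_1,U_2$ be arbitrary maps from $\{0,1\}^n$ to subsets of $[n]$. Let $D,E$ be independent uniform tuples, each of a fixed length at least $2m$. Put
$$G(x,D,E)=\alpha_1(x+E)\,\mathbf 1[D\subseteq U_1(x+E)]\cdot\alpha_2(x+D)\,\mathbf 1[E\subseteq U_2(x+D)].$$
Then for every $x$,
$$\Big|\mathbb E_{D,E}\,(-1)^{g(x+D+E)}G(x,D,E)\Big|\le 2^{\,1-\min(rm,\ell)/8}.$$

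*Proof.* Split $D=(D_1,D_2)$ and $E=(D_3,D_4)$ into parts of length at least $m$. Then $G=\phi_1\phi_2\phi_3\phi_4$, where
$$\phi_1=\alpha_1(x+E)\mathbf 1[D_2\subseteq U_1(x+E)],\qquad \phi_2=\mathbf 1[D_1\subseteq U_1(x+E)],$$
$$\phi_3=\alpha_2(x+D)\mathbf 1[D_4\subseteq U_2(x+D)],\qquad \phi_4=\mathbf 1[D_3\subseteq U_2(x+D)].$$
Each $\phi_a$ is bounded by $1$ in absolute value and does not depend on $D_a$.

Let $\delta$ be the quantity to be bounded. As in [BNS92], apply Cauchy–Schwarz four times. Step $a$ replaces $D_a$ by two independent copies $D_a^0,D_a^1$ and discards all copies of $\phi_a$. This gives
$$\delta^{16}\le\mathbb E\prod_{\omega\in\{0,1\}^4}(-1)^{g(x+D_1^{\omega_1}+\dots+D_4^{\omega_4})}.$$

Put $u_a=M(D_a^0+D_a^1)$ and $w=M(x+\sum_aD_a^0)$. The total exponent is
$$\mathrm{Tr}\sum_\omega\prod_{s=1}^4\Big(w_s+\sum_a\omega_au_{a,s}\Big).$$
Expand the product. A term in which some $u_a$ does not appear cancels when summed over $\omega_a$, because the characteristic is two. The remaining terms form the permanent of $(u_{a,s})$, which equals its determinant. Hence
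$$\delta^{16}\le\mathbb E(-1)^{\mathrm{Tr}\det(u_1,u_2,u_3,u_4)}.$$

The $u_a$ are independent. Each is a sum of at least $2m$ independent list entries, so it is $\eta$-biased for $\eta=2^{-2rm}$. By Fourier expansion, an $\eta$-biased vector lies in a given $\mathbb F_2$-subspace of codimension $\kappa$ with probability at most $2^{-\kappa}+\eta$. The $\mathbb F$-span of at most two vectors has codimension at least $2\ell$. So $u_1,u_2,u_3$ are $\mathbb F$-linearly dependent with probability at most $3(2^{-2\ell}+\eta)$.

When they are linearly independent, $u_4\mapsto\mathrm{Tr}\det(u_1,\dots,u_4)$ is a nonzero $\mathbb F_2$-linear map, so its bias is at most $\eta$. Therefore $\delta^{16}\le7\cdot2^{-2\min(rm,\ell)}$. ∎

Taking $G=1$ and $m=\ell$, and averaging over $x$, gives
$$|\mathbb E_y(-1)^{g(y)}|\le2^{1-\ell/8}.\tag{1}$$

## 4. Deterministic and randomized programs

### 4.1 Products of two decision trees

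**Lemma 6.** Let $\beta\ge2^{-r/128}$. Let $\mathcal T_1,\mathcal T_2$ be decision trees with leaf values in $[-1,1]$. Suppose that every leaf with a nonzero value leaves at least $\beta n$ variables unqueried. Then
$$\big|\mathbb E_y(-1)^{g(y)}\mathcal T_1(y)\mathcal T_2(y)\big|\le2^{1-\ell/16}.$$

*Proof.* Let $m=\lceil\ell/r\rceil\le2\ell/r$. Let $U_a(y)$ be the set of variables that $\mathcal T_a$ does not query on $y$. Define
$$\alpha_a(y)=\mathcal T_a(y)\,\big(\beta n/|U_a(y)|\big)^{2m},$$
with $\alpha_a(y)=0$ when $\mathcal T_a(y)=0$. Then $|\alpha_a|\le1$. For independent uniform $D,E\in[n]^{2m}$ and every $y$,
$$\mathcal T_1(y)\mathcal T_2(y)=\beta^{-4m}\,\mathbb E_{D,E}\ \alpha_1(y)\mathbf 1[D\subseteq U_1(y)]\cdot\alpha_2(y)\mathbf 1[E\subseteq U_2(y)].$$

The factor $\alpha_1(y)\mathbf 1[D\subseteq U_1(y)]$ is unchanged when $y$ is replaced by $y+D$. Indeed, if $D$ is unqueried on either input, both inputs reach the same leaf. Likewise, the second factor is unchanged when $y$ is replaced by $y+E$.

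Put $x=y+D+E$. For uniform $y$, this is uniform and independent of $(D,E)$. Since $y+D=x+E$ and $y+E=x+D$, the product of the two factors is $G(x,D,E)$. Lemma 5 bounds the correlation by $\beta^{-4m}2^{1-\ell/8}$, and $\beta^{-4m}\le2^{\ell/16}$. ∎

### 4.2 Proof of Theorem 4(a)

Set
$$t=\lfloor r/1000\rfloor,\qquad q=8t^2,\qquad L=\lceil tn/q\rceil\le 2tn/q,\qquad \beta=2^{-4t-3}\ge2^{-r/128}.$$
Cut the run of $B$ on $y$ into $q$ segments of $L$ steps, staying at a sink once it is reached. Let $R_j(y)$ be the set of variables queried in segment $j$. For $P\subseteq[q]$, put $U_P(y)=[n]\setminus\bigcup_{j\in P}R_j(y)$.

**Step 1: every input has a good split.** Fix $y$ and choose $i,i'\in[n]$ independently and uniformly. By Markov's inequality, with probability at least $1/2$ at most $4t$ segments query $i$ or $i'$. The probability that some segment queries both is at most
$$\sum_j(|R_j(y)|/n)^2\le tL/n\le1/4.$$
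So for at least a quarter of the pairs, at most $4t$ segments are involved and none queries both.

For such a pair, a uniformly random $P$ gives $i\in U_P(y)$ and $i'\in U_{P^c}(y)$ with probability at least $2^{-4t}$. Thus $\mathbb E_P|U_P(y)||U_{P^c}(y)|\ge2\beta n^2$. For some $P$, both sets have density at least $2\beta$.

**Step 2: a short record determines a split.** Sample $N=2\beta^{-2}(q+S+2)$ positions independently and uniformly. Fix $y$. By Hoeffding's inequality, the sample estimates the densities of all the sets $U_P(y)$ within $\beta/2$, except with probability
$$2^{q+1}\exp(-N\beta^2/2)\le2^{-S-1}.$$
Fix a sample that is accurate in this sense for all but a $2^{-S-1}$ fraction of the inputs.

The *record* $\tau(y)$ lists, for each segment, its final node and the sampled positions that it queries. There are at most $2^{q(S+N)}$ records. A record determines the output of $B$ and all the estimated densities.

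For each record $\tau$, choose $P(\tau)$ to maximize the smaller of the estimated densities of $U_P$ and $U_{P^c}$. Call $y$ *good* if both true densities are at least $\beta$ for $P=P(\tau(y))$. By Step 1, every input on which the sample is accurate is good.

**Step 3: each record is a product of two trees.** Fix $\tau$ and let $P=P(\tau)$. The tree $\mathcal T_1$ runs every segment $j\in P$ for $L$ steps, from the starting node specified by $\tau$. It outputs $1$ if all these runs match the record and at least $\beta n$ variables remain unqueried. Otherwise it outputs $0$. Define $\mathcal T_2$ in the same way from $P^c$. By induction over the segments,
$$\mathcal T_1(y)\mathcal T_2(y)=\mathbf 1[\tau(y)=\tau\text{ and $y$ is good}].$$

Summing Lemma 6 over all records gives
$$|\mathbb E(-1)^{g+B}|\le2^{-S-1}+2^{q(S+N)+1-\ell/16}.$$
Since $N\le11t^22^{8t+7}S$, we have
$$q(S+N)+S+2\le2^{27t}S\le2^{r-4}S\le\ell/16.$$
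So the second term is also at most $2^{-S-1}$. ∎

## 5. Nondeterministic programs

We prove Theorem 4(b). Set
$$t=2\lceil T/n\rceil,\qquad b=\big\lceil(16t\ln(64t))^{64}\big\rceil,\qquad q=96tb,\qquad K=qS+2.$$
Since $b=O(t^{65})$, it suffices to show $r=O(b^4)$.

Suppose instead that $r>Cb^4$, for a sufficiently large absolute constant $C$. No implied constant below depends on $C$. Every quantity of the form $2^{O(b^4)}K$ that occurs then satisfies
$$2^{O(b^4)}K\le2^{r/2}S\le\ell/r\le n/2.\tag{2}$$
This covers $q$ and all the subset sizes used below.

### 5.1 Certificates

Cut an accepting path into $q$ pieces, each with at most $\lceil T/q\rceil\le tn/q$ labelled edges. There are at most $2^{qS}$ sequences $z_0,\dots,z_q$ of endpoints, where $z_0$ is the source and $z_q$ is the target.

For such a sequence, let $\mathcal C_j$ list, in a fixed order, the partial assignments given by consistent paths from $z_{j-1}$ to $z_j$ with at most $tn/q$ labelled edges. Let $A$ be the set of *all* inputs that satisfy some member of each $\mathcal C_j$. Then $g=1$ on $A$.

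These sets cover $g^{-1}(1)$, which has density at least $1/4$ by (1). Fix a sequence for which $|A|\ge2^{n-K}$.

For $y\in A$, let $c_j(y)$ be the first member of $\mathcal C_j$ that $y$ satisfies, and let $R_j(y)$ be the set of variables it fixes. For $P\subseteq[q]$, write $c_P=(c_j)_{j\in P}$ and $R_P=\bigcup_{j\in P}R_j$. The value $c_P(y)$ determines $y$ on $R_P(y)$. Conversely,
$$\text{if $y,y'\in A$ agree on $R_P(y)\cup R_P(y')$, then $c_P(y)=c_P(y')$.}\tag{3}$$
This holds because each of the two inputs satisfies the other's first certificates.

Our goal is to find $P$ such that many sparse changes of the input preserve $c_P$, and many preserve $c_{P^c}$.

### 5.2 Measuring the remaining freedom

Let $y$ be uniform on a nonempty subset of $A$, and let $W$ be side information jointly distributed with $y$. Let $X$ be a uniform $k$-subset of $[n]$, independent of $(y,W)$. Define the *view*
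$$V=(X,\ y_{[n]\setminus X},\ W).$$
For any conditioning variable $Z$, put $\mu_i(Z)=\min_{v\in\{0,1\}}\Pr[y_i=v\mid Z]$. With $H_2$ the binary entropy function, define
$$\psi_W(k)=\frac1k\,\mathbb E\sum_{i\in X}2\mu_i(V),\qquad \sigma_W(k)=\frac1k\,\mathbb E\sum_{i\in X}H_2(\mu_i(V)).$$

Both quantities lie in $[0,1]$ and are nondecreasing in $k$. To see the latter, order $[n]$ at random, let $i$ be the first element, and let $X$ be the first $k$ elements. Increasing $k$ removes conditioning, and both $\min(p,1-p)$ and $H_2(p)$ are concave.

The chain rule along the same order gives
$$H(y_X\mid V)=\sum_{s=1}^k\sigma_W(s).\tag{4}$$
Finally, $2\mu\le H_2(\mu)\le\mu\log(3/\mu)$ on $[0,1/2]$. With Jensen's inequality, this gives
$$\psi_W(k)\le\sigma_W(k)\le\tfrac12\psi_W(k)\log\big(6/\psi_W(k)\big).\tag{5}$$

Call a random set $I\subseteq X$, jointly distributed with $(y,V)$, **nearly free** if $(V,I)$ determines $y$ outside $I$ and
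$$H(y_I\mid V,I)\ge0.99\,\mathbb E|I|.$$

The next lemma says that revealing certificates which read little of a nearly free set preserves a constant fraction of the freedom. Encoding the first satisfied term by its live variables is familiar from switching lemmas and from [LWZ20].

**Lemma 7.** Let $I$ be nearly free. Let $Q\subseteq[q]$ be independent of $(y,V,I)$, with $\mathbb E|I\cap R_Q(y)|\le\mathbb E|I|/16$. Then $W'=(W,Q,c_Q(y))$ satisfies
$$k\,\psi_{W'}(k)\ge\mathbb E|I|/4.$$

*Proof.* We use Gibbs' inequality: for positive weights $w$,
$$H(Z)\le\log\sum_zw(z)+\mathbb E\log(1/w(Z)).$$

Let $J=I\cap R_Q(y)$. Given $(V,I,Q)$, the pair $(J,y_J)$ determines $c_Q(y)$, by (3). Give this pair weight $16^{-|J|}$. The weights sum to at most $(9/8)^{|I|}$, and $\log(9/8)<0.17$. Hence
$$H(c_Q(y)\mid V,I,Q)\le0.17\,\mathbb E|I|+4\,\mathbb E|J|\le0.42\,\mathbb E|I|.$$
With $V'=(V,Q,c_Q(y))$, it follows that
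$$\mathbb E\sum_{i\in I}H_2(\mu_i(V',I))\ge H(y_I\mid V',I)\ge0.57\,\mathbb E|I|.$$

Gibbs' inequality with weights $1$ and $1/8$ gives $H_2(\mu)\le0.17+3\mu$. Therefore
$$\mathbb E\sum_{i\in X}2\mu_i(V',I)\ge\tfrac23(0.57-0.17)\,\mathbb E|I|\ge\mathbb E|I|/4.$$
By concavity, removing $I$ from the conditioning can only increase the left side. ∎

**Corollary 8.** Let $y$ be uniform on a subset of $A$ of size at least $2^{n-K'}$, and let $k\ge100K'$. If $Q$ is independent of $y$ and $\mathbb E|R_Q(y)|\le n/16$, then $\psi_{(Q,c_Q)}(k)\ge1/4$.

*Proof.* Take $W$ constant. Then $H(y_X\mid V)\ge k-K'\ge0.99k$, so $I=X$ is nearly free. Apply Lemma 7. ∎

To iterate, we need to recover a nearly free set from a lower bound on $\psi$. We do so at a scale where the conditional distribution is close to a product. This choice of scale is a relative version of correlation rounding [RT12].

**Lemma 9.** Suppose $\psi_W(k_0)\ge4^{-a}$ for an integer $a\ge1$. Put $\Lambda=600a$ and assume $k_0\Lambda^{2a\Lambda}\le n$. For some $k\in[k_0,k_0\Lambda^{2a\Lambda}]$, there is a nearly free set $I$ such that $\mathbb E|I|\ge k4^{-a}$ and $\mu_i(V)>0$ for all $i\in I$.

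*Proof.* Drop the subscript $W$. We have $4^{-a}\le\sigma(k_0)$, $\sigma\le1$ and $(1+1/\Lambda)^{2a\Lambda}\ge4^a$. So some $k=k_0\Lambda^s$ with $1\le s\le2a\Lambda$ satisfies
$$\sigma(k)\le(1+1/\Lambda)\,\sigma(k/\Lambda).$$
Since $\psi(k)\ge4^{-a}$, inequality (5) gives $\sigma(k)\le3a\,\psi(k)$. Splitting the sum in (4) at $k/\Lambda$, we get
$$\Delta:=k\sigma(k)-H(y_X\mid V)\le2k\sigma(k)/\Lambda\le0.01\,k\psi(k).$$

Given $V$, let $\nu$ be the law of $y_X$, let $\nu_i$ be its marginals, and let $\nu^*$ be their product. Then $\Delta=\mathbb E\,\mathrm{KL}(\nu\|\nu^*)$.

Given $(y,V)$, put each $i\in X$ in $I$ independently with probability $\mu_i(V)/\nu_i(y_i)$. Then $\Pr[i\in I\mid V]=2\mu_i(V)$. So $\mathbb E|I|=k\psi(k)$, and $I$ contains only coordinates with $\mu_i(V)>0$. If $i\in X\setminus I$, then $y_i$ takes its strictly more likely value. Thus $(V,I)$ determines $y$ outside $I$.

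Apply the same rule for choosing $I$ to a sample from $\nu^*$. In that experiment $y_I$ is uniform given $I$. The divergence between the two joint laws of $(y_X,I)$ is still $\mathrm{KL}(\nu\|\nu^*)$. The chain rule for divergence, conditioning first on $I$, gives
$$\mathbb E|I|-H(y_I\mid V,I)\le\Delta\le0.01\,\mathbb E|I|.$$
So $I$ is nearly free. ∎

### 5.3 Revealing almost all certificates

**Lemma 10.** Let $y$ be uniform on $A$. There are $P\subseteq[q]$ with $|P^c|\le q/(16t)$ and $k^*\le2^{O(b^4)}K$ such that $\psi_{c_P}(k^*)\ge4^{-b}/2$.

*Proof.* Define
$$\theta_1=\frac1{16t},\qquad\Theta_a=\theta_1+\dots+\theta_a,\qquad\theta_{a+1}=\frac{\Theta_a}{64a}.$$
Let $Q_1,\dots,Q_b$ be independent of each other and of $y$. The set $Q_a$ contains each $j\in[q]$ independently with probability $1-\exp(-\theta_a)\le\theta_a$. Put
$$P_a=Q_1\cup\dots\cup Q_a,\qquad W_a=(Q_1,\dots,Q_a,c_{P_a}(y)).$$

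We show by induction that $\psi_{W_a}(k_a)\ge4^{-a}$ for some $k_a\le2^{O(a^4)}K$. For $a=1$, we have $\mathbb E|R_{Q_1}|\le\theta_1tn=n/16$, so Corollary 8 applies with $k_1=100K$.

For the inductive step, apply Lemma 9 to $W_a$ and $k_a$. We obtain $k\le2^{O(a^3)}k_a$ and a nearly free set $I$. Let $w_i(y)$ be the number of $j$ with $i\in R_j(y)$. Then
$$\mathbb E|I\cap R_{Q_{a+1}}(y)|\le\theta_{a+1}\,\mathbb E\sum_{i\in I}w_i(y).$$

Put $\lambda=2a/\Theta_a$. Coordinates with $w_i\le\lambda$ contribute at most $\lambda\,\mathbb E|I|$ to the last expectation.

For the other coordinates, note that $i\in I$ implies $i\in X$ and $i\notin R_{P_a}(y)$, because $\mu_i(V)>0$. Given $y$, this event has probability $(k/n)\exp(-\Theta_aw_i)$. The function $w\exp(-\Theta_aw)$ is decreasing for $w\ge\lambda$. These coordinates therefore contribute at most
$$k\lambda\exp(-2a)\le\lambda k4^{-a}\le\lambda\,\mathbb E|I|.$$

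Altogether,
$$\mathbb E|I\cap R_{Q_{a+1}}(y)|\le2\lambda\theta_{a+1}\,\mathbb E|I|=\mathbb E|I|/16.$$
Lemma 7 completes the induction, with $k_{a+1}=k$.

By Bernoulli's inequality, $\Theta_{a+1}\ge(1+1/a)^{1/64}\Theta_a$. Hence $\Theta_b\ge b^{1/64}/(16t)\ge\ln(64t)$. Each $j$ therefore lies outside $P_b$ independently with probability at most $1/(64t)$. With $s=q/(16t)=6b$,
$$\Pr[|P_b^c|\ge s]\le\binom qs(64t)^{-s}\le(e/4)^{6b}\le4^{-b}/2.$$

Finally, $\psi_{W_b}(k_b)\ge4^{-b}$ is the average of $\psi_{c_P}(k_b)\in[0,1]$ over $P=P_b$. So some $P$ with $|P^c|<s$ has $\psi_{c_P}(k_b)\ge4^{-b}/2$. ∎

### 5.4 From freedom to random flips

Call a tuple $D$ **$P$-safe at $y\in A$** if its entries are distinct, $y+D\in A$, and $c_P(y+D)=c_P(y)$. Such a tuple avoids $R_P(y+D)$, because $y$ and $y+D$ satisfy the same certificates.

**Lemma 11.** Let $y$ be uniform on $A_0\subseteq A$. Suppose $\psi_{c_P}(k)\ge\gamma>0$ and $k\le n/2$. Then there are an integer $d\in[\gamma k/4,k]$ and a set $A_1\subseteq A_0$ of relative size at least $\gamma/(8k)$ such that every $y\in A_1$ satisfies
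$$\Pr_{D\in[n]^d}[D\text{ is $P$-safe at }y]\ge\frac{\gamma}{8k}\Big(\frac{\gamma}{24}\Big)^d.$$

*Proof.* Let $y'$ be a conditionally independent copy of $y$ given $V$, and let $Z$ be the set of positions where they differ. Then $Z\subseteq X$, $y'\in A$ and $c_P(y')=c_P(y)$. Moreover,
$$\mathbb E|Z|=\mathbb E\sum_{i\in X}2\mu_i(V)(1-\mu_i(V))\ge\gamma k/2.$$
Since $|Z|\le k$, we have $\Pr[|Z|\ge\gamma k/4]\ge\gamma/4$. So some $d\in[\gamma k/4,k]$ has $\Pr[|Z|=d]\ge\gamma/(4k)$.

Let $A_1$ consist of the $y$ with $\Pr[|Z|=d\mid y]\ge\gamma/(8k)$. It has relative size at least $\gamma/(8k)$.

Fix $y\in A_1$. For any $d$-set $Z_0$,
$$\Pr[Z=Z_0\mid y]\le\Pr[Z_0\subseteq X]=\binom kd\Big/\binom nd .$$
So the fraction of $d$-sets that are $P$-safe at $y$ is at least $\frac{\gamma}{8k}\big/\binom kd$. We have $\binom kd\le(12/\gamma)^d$. A uniform tuple has distinct entries with probability at least $2^{-d}$, and in that case it forms a uniform $d$-set. ∎

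### 5.5 Completing the proof of Theorem 4(b)

Take $P$ and $k^*$ from Lemma 10, and put
$$\gamma=4^{-b}/2,\qquad k=2^{C'b^4}K,\qquad K'=K+\log(8k/\gamma).$$
Note that $K'\le(C'+8)b^4K$. We can therefore choose the absolute integer $C'$ so that $k\ge k^*$ and $\gamma k/4\ge100K'$.

By monotonicity, $\psi_{c_P}(k)\ge\gamma$. Lemma 11 gives $d\in[100K',k]$ and $A_1\subseteq A$ with $|A_1|\ge2^{n-K'}$. At each $y\in A_1$, a uniform $D\in[n]^d$ is $P$-safe with probability at least $2^{-K'}(\gamma/24)^d$.

The remaining certificates read few variables:
$$|R_{P^c}(y)|\le\frac q{16t}\cdot\frac{tn}q=\frac n{16}.$$
For $y$ uniform on $A_1$, Corollary 8 therefore gives $\psi_{c_{P^c}}(d)\ge1/4$. A second application of Lemma 11 gives $d'\in[d/16,d]$ and $A_2\subseteq A_1$ of relative size at least $1/(32d)$. At each $y\in A_2$, a uniform $E\in[n]^{d'}$ is $P^c$-safe with probability at least $96^{-d}/(32d)$.

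Now choose $y\in\{0,1\}^n$, $D\in[n]^d$ and $E\in[n]^{d'}$ independently and uniformly. Multiplying the bounds above and using $K'\le d$, we get
$$\Pr\big[y\in A,\ D\text{ is $P$-safe at }y,\ E\text{ is $P^c$-safe at }y\big]\ge2^{-O(bd)}.\tag{6}$$

Define $G$ as in Lemma 5, with $\alpha_1=\alpha_2=\mathbf 1_A$ and, for $z\in A$,
$$U_1(z)=[n]\setminus R_P(z),\qquad U_2(z)=[n]\setminus R_{P^c}(z).$$
Put $x=y+D+E$, which is uniform and independent of $(D,E)$. The event in (6) implies $G(x,D,E)=1$, since $x+E=y+D$ and $x+D=y+E$. So $\mathbb E\,G\ge2^{-O(bd)}$.

On the other hand, suppose $G(x,D,E)=1$. Then $y$ satisfies $c_j(x+E)$ for every $j\in P$, because $D$ avoids the variables of those certificates. Similarly, $y$ satisfies $c_j(x+D)$ for every $j\notin P$. Thus $y$ satisfies a member of every list, so $y\in A$ and $g(y)=1$. It follows that
$$\mathbb E\,G=\big|\mathbb E(-1)^{g(x+D+E)}G\big|.$$

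Apply Lemma 5 with $m=\lfloor d'/2\rfloor\ge d/64$. By (2), $rm\le rk\le\ell$. We obtain
$$2^{-O(bd)}\le\mathbb E\,G\le2^{1-rd/512}.$$
Hence $r=O(b)$, which contradicts $r>Cb^4$ for large $C$. This proves Theorem 4(b), and with it Theorem 2. ∎
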